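\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sP}{\mathsf P}
\newcommand{\sN}{\mathsf N}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\id}{\mathrm{id}}
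\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Ideal MHD below the Lipschitz threshold]
{Power series expansions for the probabilistic Cauchy theory of ideal
magnetohydrodynamics on $\R^3$ below the Lipschitz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ideal incompressible magnetohydrodynamics (MHD) on $\R^3$ near a
uniform magnetic field, with Wiener randomized data of regularity $s$.
For every $s>\frac12$, outside an event whose probability is exponentially
small in the square of the field strength, we construct a global solution
as the limit of smooth solutions. It conserves energy and scatters.
The data need not be Lipschitz, and may lie almost two derivatives below the
classical Sobolev threshold $\frac52$. When the initial magnetic field is
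uniform, we also prove almost sure local well-posedness with no restriction
on the size of the data. The proof uses higher order expansions, resembling those of
B\'enyi, Oh, and Pocovnicu, in Lagrangian coordinates, where they can be
summed to infinite order. We show that the first term of the expansion
diverges for $s\le\frac12$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ideal magnetohydrodynamics}
We consider the Cauchy problem
\begin{equation}\label{MHD}
\begin{cases}
\partial_t u+u\cdot\nabla u-B\cdot\nabla B+\nabla p=0,\\
\partial_t B+u\cdot\nabla B-B\cdot\nabla u=0,\qquad \dv u=\dv B=0,\\
(u,B)|_{t=0}=(u_0,\bar B+b_0),
\end{cases}
\quad (t,x)\in\R\times\R^3,
\end{equation}
where $\bar B\neq0$ is a constant vector. We write $b=B-\bar B$ and
$z^\pm=u\pm b$. In the linear approximation, $z^\pm$ is an Alfv\'en wave
moving with velocity $\mp\bar B$.

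The problem \eqref{MHD} is locally well-posed in $H^s$ for $s>\frac52$;
see \cite{Sch}. Bardos, Sulem, and Sulem \cite{BSS} proved that localized
data with H\"older continuous gradient give global solutions if $|\bar B|$
is large. Sobolev versions of this theorem, some uniform in the
dissipation, appear in \cite{CL,HXY,WZ}. All of these results control the
Lipschitz norm of $(u,B)$. For the Euler equations, which correspond to
$B=0$, well-posedness already fails in $H^{5/2}$ \cite{BL}, and rough weak
solutions of MHD are known to be very flexible \cite{BBV,FLS}.
The lowest threshold that we know for \eqref{MHD} is due to H.~Zhang
\cite{Z}: local well-posedness for $b_0=0$ and $u_0\in H^s$, $s>2$, obtained
from a null structure in Lagrangian coordinates.\footnote{We quote this
result from memory. It is not used below.}

For semilinear dispersive equations, randomizing the data often restores
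well-posedness below the deterministic threshold
\cite{Bo,BT,BOP,Br,DNY}. We ask whether this can happen for an inviscid
incompressible fluid whose velocity is not Lipschitz, and in particular
whether the theorem of Bardos, Sulem, and Sulem holds for typical data of
this kind. We know of no earlier result in this direction.
Colombo, Hess-Childs, and Rowan \cite{CHR} recently proved almost sure
well-posedness for transport by a \emph{given} random H\"older field.
In \eqref{MHD} the rough fields are themselves the unknowns.

We use the Wiener randomization \cite{ZF,LM,BOP1}. Fix a real even
$\psi\in C_c^\infty([-1,1]^3)$ whose integer translates sum to one.
Let $\{g_n\}_{n\in\Z^3}$ be standard complex Gaussians, independent apart
from the relation $g_{-n}=\overline{g_n}$ (so $g_0$ is a standard real
Gaussian). Set
\begin{equation}\label{rand}
\phi^\omega=\sum_{n\in\Z^3}g_n(\omega)\,\psi(D-n)\phi .
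\end{equation}
We take $\phi$ in the space $\cF^s$ of real divergence free vector fields with
\[
\|\phi\|_{\cF^s}:=\max_{|\nu|\le4}\,\sup_{k\in\R^3}\,
\jb k^{s+\frac32}|\partial^\nu\widehat\phi(k)|<\infty .
\]
This is the analogue on $\R^3$ of the usual Gaussian Fourier series with
power law coefficients. An example is
\begin{equation}\label{example}
\widehat\phi(k)=i\,\jb k^{-s-\frac52}\,k\times e,\qquad e=(0,0,1).
\end{equation}
Almost surely, its randomization belongs to $H^\sigma$ for all $\sigma<s$
but not to $H^s$. For $s<1$, its curl is therefore not even square integrable.

\subsection{Main results}
Let $u_0=\phi_1^\omega$ and $b_0=\phi_2^\omega$ be randomized with two
independent families of Gaussians. For dyadic $N$, let $(u^N,b^N)$ be the
smooth solution of \eqref{MHD} whose data are obtained by restricting
\eqref{rand} to $|n|\le N$.

\begin{theorem}\label{THM:1}
Let $\frac12<\alpha<s<1$ and $\phi_1,\phi_2\in\cF^s$. There is an event
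$\Sigma$ with
\[
P(\Sigma^c)\le C\exp\bigg(-\frac{c\,|\bar B|^2}
{(\|\phi_1\|_{\cF^s}+\|\phi_2\|_{\cF^s})^2}\bigg),
\]
where $C,c>0$ depend only on $\alpha,s,\psi$, on which the following hold.

\smallskip\noindent
\textup{(i)} Every $(u^N,b^N)$ is global. As $N\to\infty$, these solutions
converge in $L^2\cap C^\alpha$, uniformly in $t\in\R$, to a weak solution
$(u,b)$ of \eqref{MHD}.

\smallskip\noindent
\textup{(ii)} Let $\chi\in C_c^\infty(\R^3)$ be real, even, and equal to one
near the origin. The solutions with data $\chi(\delta D)(u_0,b_0)$ are
global for small $\delta$, and converge in the same sense to $(u,b)$ as
$\delta\to0$.

\smallskip\noindent
\textup{(iii)} The norms $\|z^\pm(t)\|_{L^2}$ are conserved. The velocity
$u$ has a unique flow, which consists of $C^1$ diffeomorphisms with
uniformly bounded derivatives.

\smallskip\noindent
\textup{(iv)} The functions $z^\pm(t,\cdot\mp t\bar B)$ have limits in
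$L^2\cap L^\infty$ as $t\to\infty$ and as $t\to-\infty$.
\end{theorem}

For short times the size of the velocity plays no role.

\begin{theorem}\label{THM:2}
Under the same assumptions, there is an event $\Sigma'$ with
\[
P((\Sigma')^c)\le C\exp\big(-c\,|\bar B|^2/\|\phi_2\|_{\cF^s}^2\big)
\]
on which \textup{(i)}, \textup{(ii)}, and \textup{(iii)} hold with $\R$
replaced by an interval $[-T_\omega,T_\omega]$, $T_\omega>0$.
If $\phi_2=0$, then $P(\Sigma')=1$ for every $\bar B\ne0$.
\end{theorem}

Thus, for random data, the local threshold drops from $2$ to $\frac12$,
and the global theory extends below the Lipschitz class.

\begin{remark}
As is customary for random data \cite{Bo,DNY}, well-posedness means here
that smooth solutions converge to a limit which does not depend on the
cutoff. We do not claim uniqueness among all weak solutions. The smallness
of $b_0$ relative to $\bar B$ keeps the magnetic field away from zero, and
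our method does not treat fields with zeros.
\end{remark}

\subsection{Power series expansions and the associated critical regularity}
Our argument has a parallel in the work of B\'enyi, Oh, and Pocovnicu \cite{BOP} on
the cubic Schr\"odinger equation. They expand the solution in powers of the
random linear solution, to an order that grows as the regularity approaches
a limiting value. Randomness is used only through a linear estimate. The
gain at each further order is deterministic, and comes from the interaction
of waves with different velocities.

In Eulerian variables, every step of such an expansion for \eqref{MHD}
loses a derivative. We expand in Lagrangian variables instead. Take
$\bar B=e$, and label the particles so that their positions
$X(t,y)=y+\xi(t,y)$ satisfy $\partial_tX=u\circ X$ and
$\partial_3X=B\circ X$. With $D_\pm=\partial_t\pm\partial_3$, the system becomes
\begin{equation}\label{Lag}
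D_+D_-\xi=-(\nabla p)\circ X,\qquad \det\nabla X=1,
\end{equation}
and $z^\pm\circ X=D_\pm\xi$. We then perform two expansions.

The first produces the labels at $t=0$. They come from the field lines of
$e+b_0$, a field which is only H\"older continuous. Consider the part of
$\nabla b_0$ at frequency $M$. It has size $M^{1-s}$, but its integral along
a transversal curve that is independent of it has size $M^{\frac12-s}$.
This linear estimate is our only probabilistic input. The true field lines
are not independent of this part. We therefore expand around the field
lines of the lower frequencies, and each order gains a small negative power
of $M$.

The second expansion solves \eqref{Lag}. The pressure couples only waves
that move in opposite directions. This allows us to bound the $n$th order
term by $C^n$ times the $n$th power of the linear one, with no loss of
derivatives. As in \cite{BOP}, the solution map factorizes into a stochastic
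step and a continuous deterministic step:
\[
(u_0,b_0)\longmapsto (z_0^\pm\circ X|_{t=0})\longmapsto \xi .
\]
Both expansions need $s>\frac12$. Appendix \ref{APP} shows that this
restriction is necessary already for the first order term. We do not prove
ill-posedness for $s\le\frac12$.

\begin{remark}
Several tools come from other works. Conditioning on the lower frequencies
follows Bringmann \cite{Br} and Deng, Nahmod, and Yue \cite{DNY}.
Averaging a rough field along all translates of a curve is an idea of
Catellier and Gubinelli \cite{CG}. Our construction of the field lines is
close in spirit to \cite{CHR}. Lagrangian labels that straighten a smooth
magnetic field were used by Abidi and Zhang \cite{AZ}, and the null
structure of \eqref{Lag} appears in \cite{Z}. Product spaces in null
coordinates come from the theory of one-dimensional wave maps
\cite{KT,BLS}, and Lemma \ref{LEM:prod} is Young's argument \cite{Y}.
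\end{remark}

Section \ref{SEC:2} introduces the function spaces. Section \ref{SEC:3}
treats the field lines and the first order term, and Section \ref{SEC:4}
the higher order terms. The two theorems are proved in Sections
\ref{SEC:5} and \ref{SEC:6}.

\medskip\noindent
{\bf Notations:}
We rotate the coordinates, and divide $(u,B)$ by $|\bar B|$ while rescaling
time, so that $\bar B=e$. This divides $\phi_1,\phi_2$ by $|\bar B|$.
The orientation of the lattice in \eqref{rand} will be irrelevant.
We fix exponents
\[
\tfrac12<\alpha<\beta<\gamma<s<1,\qquad \theta=\tfrac1{10}(s-\gamma),
\]
on which all constants may depend. We write $y=(y',y_3)$ and
$(\nabla X)_{ij}=\partial_jX^i$. The letters $L,M,N$ denote dyadic integers.

\section{Function spaces and linear estimates}\label{SEC:2}

\subsection{Function spaces and their properties}
We use the three translation groups
\[
\tau_h^\pm F(t,y)=F(t+h,y\pm he),\qquad \tau_hF(y)=F(y+he).
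\]
For each of them we set $\delta_h=\tau_h-1$ and
$m_h=\int_0^h\tau_\sigma\,d\sigma$, with the corresponding superscript.
Thus $\delta_h^\pm=m_h^\pm D_\pm$. Define the weights
\[
w_0=\jb{y'}^{-\frac13},\qquad w_\pm=\jb{y\pm te}^{-\frac43}w_0,\qquad
w=\jb{y+te}^{-\frac43}\jb{y-te}^{-\frac43}.
\]
They change by bounded factors under bounded translations, and
\begin{equation}\label{w1}
w\le w_\pm\le w_0\le1,\qquad w_+w_-\le ww_0,\qquad
\sup_t\|w_\pm(t)\|_{L^2}<\infty .
\end{equation}
Since $\sum_{j\in\Z}\jb{y+2je}^{-4/3}\les w_0$, we also have
\begin{equation}\label{w2}
\sum_{j\in\Z}\tau_j^\mp w\les w_\pm,\qquad
\sum_{j\in\Z}\tau_j^\pm w_\pm\les w_0 .
\end{equation}
For a weight $\varpi$ and a continuous function $F$, let
\[
\|F\|_{E(\varpi)}=\sup\frac{|F|}{\varpi}
+\sup_{0<|v|\le1}\sup\frac{|F(t,y+v)-F(t,y)|}{|v|^\theta\,\varpi(t,y)} .
\]
Then $E(\varpi_1)E(\varpi_2)\subset E(\varpi_1\varpi_2)$.
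We work on the time interval $I=\R$ or $I=[-T,T]$ with $T\le\frac12$.
Suprema are always taken over the points at which the expression is
defined. Constants do not depend on $I$ unless we say otherwise.

Given a norm $E$ and one of the three groups, define
\[
\|F\|_{\sP E}=\|F\|_E+\sup_{0<h\le1}h^{-\kappa}\|\delta_hF\|_E,\qquad
\|F\|_{\sN E}=\sup_{0<h\le1}h^{-\kappa}\|m_hF\|_E .
\]
For $\tau^\pm$ we take $\kappa=\beta$ and write $\sP_\pm,\sN_\pm$.
For $\tau$ we take $\kappa=\gamma$. These norms measure $\kappa$ and
$\kappa-1$ derivatives along the group. We apply them only to continuous
functions. The constructions for $\tau^+$ and $\tau^-$ commute, and all the
resulting norms are lower semicontinuous under locally uniform convergence.

\begin{lemma}\label{LEM:prod}
Let $E_1,E_2,E_3$ be norms of the above type such that
$\|GF\|_{E_3}\les\|G\|_{E_1}\|F\|_{E_2}$. Then
\[
\|GF\|_{\sP E_3}\les\|G\|_{\sP E_1}\|F\|_{\sP E_2},\qquad
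\|GF\|_{\sN E_3}\les\|G\|_{\sP E_1}\|F\|_{\sN E_2}.
\]
\end{lemma}

\begin{proof}
The first bound follows from
$\delta_h(GF)=\delta_hG\cdot\tau_hF+G\,\delta_hF$.
For the second, normalize both norms to be one, let $h_j=2^{-j}h$, and set
$S_j=\sum_{0\le i<2^j}\tau_{ih_j}(G\,m_{h_j}F)$.
Then $S_j\to m_h(GF)$ locally uniformly, $\|S_0\|_{E_3}\les h^\kappa$, and
\[
S_{j+1}-S_j=\sum_{0\le i<2^j}\tau_{ih_j}
\big(\delta_{h_{j+1}}G\cdot\tau_{h_{j+1}}m_{h_{j+1}}F\big).
\]
The $E_3$ norm of this difference is $O(2^jh_j^{2\kappa})$. Since
$\kappa>\frac12$, the sum over $j$ is $O(h^{2\kappa})$.
\end{proof}

For functions of $y$ alone, we set
\[
\bA=\sP E(1),\qquad \bB=\sN E(\jb y^{-2}),\qquad
\|a\|_{\bD}=\|a\|_{\bB}+\|\nabla a\|_{\bB}.
\]
The space $\bA$ is complete, and Lemma \ref{LEM:prod} gives
\begin{equation}\label{prod0}
\bA\cdot\bA\subset\bA,\qquad \bA\cdot\bB\subset\bB .
\end{equation}
For functions of $(t,y)$, we set
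\[
\cA=\sP_+\sP_-E(w_0),\qquad \cZ_\pm=\sN_\pm\sP_\mp E(w_\pm),\qquad
\cN(\varpi)=\sN_+\sN_-E(\varpi).
\]
Two applications of Lemma \ref{LEM:prod}, together with \eqref{w1}, give
\begin{equation}\label{prod1}
\begin{gathered}
\cA\cdot\cA\subset\cA,\qquad \cA\cdot\cZ_\pm\subset\cZ_\pm,\\
\cA\cdot\cN(w)\subset\cN(ww_0),\qquad \cZ_+\cdot\cZ_-\subset\cN(ww_0).
\end{gathered}
\end{equation}
The last inclusion is the bilinear estimate for waves moving in opposite
directions. With $\Xi=(\xi,\nabla\xi)$ and $0<h,h'\le1$, our solution norms are
\begin{align*}
\|\xi\|_{\cX}&=\|\Xi\|_{E(w_0)}
+\sum_\pm\sup_h h^{-\beta}\|\delta_h^\pm\Xi\|_{E(w_\pm)}
+\sup_{h,h'}(hh')^{-\beta}\|\delta_h^+\delta_{h'}^-\Xi\|_{E(w)},\\
\|F\|_{\cY}&=\|F\|_{\cN(w)}+\|\nabla F\|_{\cN(w)} .
\end{align*}
We write $\cX_I$ when the interval matters. This space is complete.

Let $\cS(\varpi)$ be the class of functions whose spatial derivatives of all
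orders are jointly continuous and $O(\varpi)$. We call $\xi$ \emph{regular}
if $\xi\in\cS(w_0)$, $D_\pm\xi\in\cS(w_\pm)$, and $D_+D_-\xi\in\cS(w)$.
All spatial derivatives of a regular $\xi$ belong to $\cX$, and by \eqref{w1},
\begin{equation}\label{emb}
\|\Xi\|_{\cA}+\|D_+\Xi\|_{\cZ_+}+\|D_-\Xi\|_{\cZ_-}\les\|\xi\|_{\cX}.
\end{equation}

\subsection{Linear estimates}
We begin with the singular integrals that appear in the pressure.

\begin{lemma}\label{LEM:CZ}
Let $R$ be a Fourier multiplier in $y$ whose symbol is homogeneous of degree
zero and smooth away from the origin. Then $R$ maps $\cS(ww_0)$ into
$\cS(w)$, and
\[
\|RF\|_{E(w)}\les\|F\|_{E(ww_0)},\qquad \|RF\|_{\cN(w)}\les\|F\|_{\cN(ww_0)} .
\]
\end{lemma}

\begin{proof}
Since $R$ commutes with space-time translations, it is enough to prove the
first bound at a fixed time. Split the kernel by a smooth radial cutoff at
unit distance. The local part is bounded on $E(ww_0)$ by the classical
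H\"older estimate for singular integrals. The other part is
$O(\jb y^{-3})$ and commutes with differences. It therefore remains to show that
\begin{equation}\label{conv}
\int\jb{y-v}^{-3}(ww_0)(t,v)\,dv\les w(t,y).
\end{equation}
By symmetry, assume $r_+:=\jb{y+te}\le r_-:=\jb{y-te}$.
In the region $|y-v|\le r_+/2$ we have $w(t,v)\sim w(t,y)$, and
\[
\int_{\R^3}\jb{y-v}^{-3}w_0(v)\,dv
\les\int_{\R^2}\jb{y'-v'}^{-2}\jb{v'}^{-\frac13}dv'\les1
\]
by H\"older's inequality with exponents $\frac76$ and $7$.
Next consider a dyadic shell $|y-v|\sim r\gtrsim r_+$. If $|y-v|\le r_-/2$,
then $\jb{v-te}\sim r_-$, and the shell contributes $O(r^{-4/3}r_-^{-4/3})$.
Otherwise $r\gtrsim r_-$. We then bound $w(t,v)$ by
$\jb{v+te}^{-8/3}+\jb{v-te}^{-8/3}$, and the shell contributes $O(r^{-8/3})$.
Summing over the shells gives \eqref{conv}.
\end{proof}

Let $\cI a(y)=\int_{-\infty}^0a(y+\sigma e)\,d\sigma$. We define the linear
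solution and the Duhamel integral by
\begin{align*}
\zeta[a^+,a^-](t,y)&=\tfrac12\,\cI a^+(y+te)-\tfrac12\,\cI a^-(y-te),\\
\cD F(t,y)&=\frac12\int_0^t\int_{-(t-t')}^{t-t'}F(t',y+\sigma e)\,d\sigma\,dt' .
\end{align*}
Then $D_+D_-\zeta=0$, $D_\pm\zeta|_{t=0}=a^\pm$, and $D_+D_-\cD F=F$.

\begin{lemma}\label{LEM:lin}
\textup{(i)} If $a$ is continuous and $O(\jb y^{-2})$, then
$\|\cI a\|_{\bA}\les\|a\|_{\bB}$.

\noindent
\textup{(ii)} If $a,a^\pm\in\cS(\jb y^{-2})$, then $\zeta[a^+,a^-]$ is regular and
\[
\|\zeta[a^+,a^-]\|_{\cX}\les\|a^+\|_{\bD}+\|a^-\|_{\bD},\qquad
\|\zeta[a,a]\|_{\cX_{[-T,T]}}\les T^{\gamma-\beta}\|a\|_{\bD}.
\]

\noindent
\textup{(iii)} If $F\in\cS(w)$, then $\cD F$ is regular and
$\|\cD F\|_{\cX}\les\|F\|_{\cY}$.
\end{lemma}

\begin{proof}
We have $\cI a=\sum_{j\ge1}\tau_{-j}m_1a$ and $\delta_h\cI a=m_ha$.
This gives (i), and also $\|\cI a\|_{E(w_0)}\les\|a\|_{\bB}$.
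For (ii), note that
\[
\delta_h^+\zeta=\tfrac12(m_{2h}a^+)(y+te),\qquad
\delta_h^+\delta_{h'}^-\zeta=0,\qquad \jb{y+te}^{-2}\le w_+,
\]
and similarly for $\delta_h^-\zeta$ and for $\nabla\zeta$. This proves the
first bound. The second follows since
$\zeta[a,a]=\frac12\int_{-t}^ta(y+\sigma e)\,d\sigma$ and only $h\le2T$ occurs.

For (iii), regularity follows from \eqref{w2} and
$D_\pm\cD F=\int_0^t\tau^\mp_{-r}F\,dr$.
The operator $\cD$ commutes with spatial derivatives and differences, and
$\delta_h^+\delta_{h'}^-\cD F=m_h^+m_{h'}^-F$. It is thus enough to show that
the bounds $|m_h^+m_{h'}^-F|\le(hh')^\beta w$ imply
\begin{equation}\label{Duh}
|\delta_h^\pm\cD F|\les h^\beta w_\pm,\qquad |\cD F|\les w_0 .
\end{equation}
The assumption bounds the integral of $F$ over rectangles with null sides in
the $(t,y_3)$ plane. Consider a triangle with base on $\{t=0\}$ and two null
sides of length $h\le1$. It is a union of $2^{j-1}$ null squares of side
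$2^{-j}h$, $j\ge1$. Since $\beta>\frac12$, the integral of $F$ over it is
$O(h^{2\beta}w)$, with $w$ evaluated at any of its points. Now
\[
\delta_h^+\cD F=\int_0^h\int_0^{t+\sigma}\tau^-_{-r}\tau_\sigma^+F\,dr\,d\sigma .
\]
By splitting the increment, we may assume that $t$ and $t+h$ do not have
opposite signs. The domain of integration is then one such triangle together
with a null rectangle of width $h$. Cut the rectangle into pieces of length
one and a remainder, and use \eqref{w2}. This gives the first bound in
\eqref{Duh} for the sign $+$, and the sign $-$ is symmetric.
The second bound follows by summing the increments $\delta^+$ from $t=0$,
again with \eqref{w2}.
\end{proof}

Finally, the $\cX$ norm controls the physical fields. Put $I'=\R$ if $I=\R$,
and $I'=[-\frac T2,\frac T2]$ if $I=[-T,T]$.

\begin{lemma}\label{LEM:field}
Let $\xi$ be regular on $I$, with $\|\xi\|_{\cX}\le1$. For $t\in I'$ and $|v|\le1$,
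\[
|D_\pm\xi(t,y)|+|v|^{-\beta}|D_\pm\xi(t,y+v)-D_\pm\xi(t,y)|\les_I w_\pm(t,y).
\]
If $I=\R$, then also $|\delta_h^\mp D_\pm\xi|\les w$ for $0<h\le1$.
\end{lemma}

\begin{proof}
We treat $D_+\xi$. Let $A_h=h^{-1}\delta_h^+\xi$, so that
$|A_h|+|\nabla A_h|\les h^{\beta-1}w_+$. We have
\[
A_{2h}-A_h=\frac{\delta_h^+\delta_h^+\xi}{2h}=G_h+H_h,\qquad
G_h=\frac{(\tau_h^+-\tau_h^-)\delta_h^+\xi}{2h},\qquad
H_h=\frac{\delta_h^-\delta_h^+\xi}{2h}.
\]
The operator $\tau_h^+-\tau_h^-$ is a spatial difference of length $2h$.
Hence $|G_h|\les h^\beta w_+$. Moreover,
$|H_h|+|\nabla H_h|\les h^{2\beta-1}w$.
Let $r_0=1$ if $I=\R$, and $r_0=T/2$ otherwise. For $r\le r_0$,
\[
D_+\xi=A_r-\sum_{j\ge1}(G_{2^{-j}r}+H_{2^{-j}r}).
\]
Taking $r=r_0$ bounds $|D_+\xi|$. Taking $r=|v|\le r_0$ bounds the increment
by a multiple of $(r\cdot r^{\beta-1}+r^\beta+r\cdot r^{2\beta-1})w_+$.
For the last claim, apply the same argument to $\delta_h^-\xi$, for which
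all of the above bounds hold with $w$ in place of $w_+$.
\end{proof}

\section{On the field lines and the first order term}\label{SEC:3}

Let $\cB_M$ be the class of $G\in\cS(\jb x^{-4})$ on $\R^3$ whose Fourier
transform is supported in $\{|k|\le3M\}$. For a continuous map $X$ with
$X-\id$ bounded, define
\[
[G]_X=\sup_{v\in\R^3}\jb v^{-4}\,\|G(X(\cdot)+v)\|_{\bB}.
\]

\subsection{The probabilistic estimate}
Let $\phi_M^\omega\in\cB_M$ be the part of \eqref{rand} with $M/2<|n|\le M$,
or with $|n|\le1$ when $M=1$.

\begin{lemma}\label{LEM:prob}
Let $X$ be a deterministic $C^1$ map with
$\|X-\id\|_\infty+\|\nabla X-\Id\|_\infty\le\frac12$. For all $r\ge2$,
\[
\big\|[\phi_M^\omega]_X\big\|_{L^r(\Omega)}
\les\sqrt r\,M^{-1-3\theta}\|\phi\|_{\cF^s}.
\]
\end{lemma}

\begin{proof}
Assume $\|\phi\|_{\cF^s}=1$ and write $\phi_n=\psi(D-n)\phi$. Fix $y,v$ and
$0<h\le1$, and let $c(\sigma)=X(y+\sigma e)+v$. We claim that, for $j=0,1$
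and any bounded function $f$,
\begin{equation}\label{var}
\sum_n\bigg|\int_0^h\nabla^j\phi_n(c(\sigma))f(\sigma)\,d\sigma\bigg|^2
\les M^{2j-2s}\min\Big(h^2,\frac hM\Big)\jb{y+v}^{-8}\|f\|_\infty^2,
\end{equation}
where $n$ runs over the $M$th shell. Indeed, the Fourier transform of
$\jb x^4\nabla^j\phi_n$ is supported in $n+[-1,1]^3$ and is
$O(M^{j-s-3/2})$. Let $\mu$ be the image under $c$ of the measure
$\jb{c(\sigma)}^{-4}f(\sigma)\,d\sigma$ on $[0,h]$. By the Cauchy--Schwarz
inequality on each cube, the left side of \eqref{var} is at most a multiple of
\[
M^{2j-2s-3}\int_{|k|\le3M}|\widehat\mu(k)|^2dk
\les M^{2j-2s}\iint\jb{M(x-\tilde x)}^{-2}\,d|\mu|(x)\,d|\mu|(\tilde x).
\]
Here we majorized the indicator of the ball by a dilated Schwartz function.
Since $|c(\sigma)-c(\tilde\sigma)|\ge\frac12|\sigma-\tilde\sigma|$ and
$\jb{c(\sigma)}\sim\jb{y+v}$, we obtain \eqref{var}.

Put $\gamma'=\gamma+5\theta=s-5\theta$. Then
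$\min(h^2,h/M)\le h^{2\gamma'}M^{2\gamma'-2}$. Consider
\[
H_h(y,v)=\jb y^2\jb v^{-4}\int_0^h\phi_M^\omega(X(y+\sigma e)+v)\,d\sigma .
\]
We apply \eqref{var} with $f=1$, or with $f$ an entry of
$\nabla X(y+\sigma e)$. By the moment bounds for Gaussian sums and
$\jb y^3\les\jb v^3\jb{y+v}^3$,
\[
\|H_h(y,v)\|_{L^r(\Omega)}+M^{-1}\|\nabla_{y,v}H_h(y,v)\|_{L^r(\Omega)}
\les\sqrt r\,M^{-1-5\theta}h^{\gamma'}\jb y^{-1}\jb v^{-1}.
\]
Let $q=6/\theta$. Morrey's inequality in $\R^6$ at scale $M^{-1}$ reads
\[
\|H\|_{C^\theta}\les M^{2\theta}\big(\|H\|_{L^q}+M^{-1}\|\nabla H\|_{L^q}\big).
\]
We may assume $r\ge q$. Minkowski's inequality then gives
\[
\big\|\,\|H_h\|_{C^\theta}\big\|_{L^r(\Omega)}\les\sqrt r\,M^{-1-3\theta}h^{\gamma'} .
\]
By binary expansion of $h$, the supremum defining $\bB$ is comparable to the
supremum over $h=2^{-i}$, $i\ge0$. Hence
$[\phi_M^\omega]_X\les\sum_{h=2^{-i}}h^{-\gamma}\|H_h\|_{C^\theta}$, and the
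lemma follows since $\gamma'>\gamma$.
\end{proof}

\subsection{Expansion around a family of curves}
The next lemma transfers the bound to curves that may depend on the field.

\begin{lemma}\label{LEM:exp}
Let $G\in\cB_M$ and $d,\tilde d\in\bA$, and let $K$ be a Schwartz function. Then
\begin{gather}
[K*G]_X\les\|\jb v^4K\|_{L^1}[G]_X,\qquad [\nabla G]_X\les M[G]_X,\label{e1}\\
[G]_{X+d}\le \exp(CM\|d\|_{\bA})\,[G]_X .\label{e2}
\end{gather}
If $M(\|d\|_{\bA}+\|\tilde d\|_{\bA})\le4$, then
\begin{equation}\label{e3}
\|G(X+d)-G(X+\tilde d)\|_{\bB}\les M\|d-\tilde d\|_{\bA}[G]_X .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is Minkowski's inequality. The second follows from it,
because on $\cB_M$ each $\partial_j$ is convolution with $M^4K_j(M\cdot)$
for a fixed Schwartz function $K_j$. Since $G$ is entire, we have the
locally uniformly convergent expansion
\[
G(X+v+d)=\sum_\nu\frac1{\nu!}\,\partial^\nu G(X+v)\,d^\nu .
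\]
By \eqref{e1} and \eqref{prod0}, the $\bB$ norm of the term with index $\nu$
is at most $\frac1{\nu!}(CM\|d\|_{\bA})^{|\nu|}\jb v^4[G]_X$.
Summing gives \eqref{e2}. For \eqref{e3}, write the difference as
\[
\int_0^1\nabla G\big(X+\tilde d+\sigma(d-\tilde d)\big)(d-\tilde d)\,d\sigma
\]
and use \eqref{prod0}, \eqref{e1}, and \eqref{e2}.
\end{proof}

We now construct the labels. Given real divergence free fields
$b_M\in\cB_M$, put $b_{\le M}=\sum_{L\le M}b_L$. We look for
$X_M=\id+\rho_M$ with $\rho_M$ bounded and
\begin{equation}\label{lines}
\rho_M=\cI(b_{\le M}\circ X_M).
\end{equation}
Then $\partial_3X_M=(e+b_{\le M})\circ X_M$. By convention,
$X_{1/2}=\id$ and $b_{\le1/2}=0$.

All derivatives of $b_{\le M}$ are $O(\jb x^{-4})$, so they are uniformly
integrable along these curves. Gronwall's inequality, applied to differences
and to difference quotients, shows that a bounded solution of \eqref{lines}
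is unique, is smooth with bounded derivatives, and has $\nabla\rho_M\to0$ as
$y_3\to-\infty$. Liouville's formula then gives $\det\nabla X_M=1$.

\begin{proposition}\label{PROP:lines}
There is $\eta_1>0$ such that the following holds for $\eta\le\eta_1$.
Suppose that $X_{L/2}$ exists and that
\begin{equation}\label{hyp}
[b_L]_{X_{L/2}}\le\eta L^{-1-\theta}
\end{equation}
for every $L\le M$. Then $X_M$ exists, and
\begin{equation}\label{incr}
\|\rho_M-\rho_{M/2}\|_{\bA}\les\eta M^{-1-\theta},\qquad
\|\nabla\rho_M-\nabla\rho_{M/2}\|_{\bA}\les\eta M^{-\theta}.
\end{equation}
In particular, $X_M$ satisfies the assumption of Lemma \ref{LEM:prob}.
If, moreover, $G_L\in\cB_L$ and $[G_L]_{X_{L/2}}\le\Lambda L^{-1-\theta}$
for $L\le M$, then
\begin{equation}\label{data}
\|G_{\le M}\circ X_M-G_{\le M/2}\circ X_{M/2}\|_{\bD}\les\Lambda M^{-\theta}.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1: the field lines.}
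We prove the first bound in \eqref{incr} by induction, with constant $2C_1$,
where $C_1$ is the constant in Lemma \ref{LEM:lin}\,(i). If $\eta_1$ is small,
the induction hypothesis gives
\begin{equation}\label{near}
L\|X_{M/2}-X_{L/2}\|_{\bA}\le1\qquad\text{for all }L\le M .
\end{equation}
The increment $d=\rho_M-\rho_{M/2}$ must be a fixed point of
\[
\Phi(d)=\cI\big[b_{\le M}(X_{M/2}+d)-b_{\le M/2}(X_{M/2})\big].
\]
We have $\|\Phi(0)\|_{\bA}\le C_1\eta M^{-1-\theta}$. On the ball
$\|d\|_{\bA}\le M^{-1}$, we apply \eqref{e3} to each $b_L$ with base map
$X_{L/2}$, which \eqref{near} allows. The Lipschitz constant of $\Phi$ is
therefore at most $C\eta\sum_LL^{-\theta}\le\frac12$. Thus $\Phi$ has a fixed
point of norm at most $2C_1\eta M^{-1-\theta}$.

\smallskip\noindent
{\bf Step 2: compositions.}
For $j=0,1$, put $G^{j,M}=(\nabla^jG_{\le M})\circ X_M$.
By Lemma \ref{LEM:exp}, \eqref{near}, and Step 1,
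\begin{equation}\label{comp}
\|G^{j,M}-G^{j,M/2}\|_{\bB}
\les\Lambda M^{j-1-\theta}+\Lambda\sum_{L<M}L^{j-\theta}M^{-1-\theta}
\les\Lambda M^{j-1-\theta}.
\end{equation}
Summing gives $\|G^{j,M}\|_{\bB}\les\Lambda$. The same bounds hold for $b$,
with $\Lambda=\eta$.

\smallskip\noindent
{\bf Step 3: derivatives.}
Differentiating \eqref{lines}, we get
$\nabla\rho_M=\cI\big[b^{1,M}(\Id+\nabla\rho_M)\big]$.
The norm $\|\nabla\rho_M\|_{\bA}$ is finite, so \eqref{prod0} and absorption
give $\|\nabla\rho_M\|_{\bA}\les\eta$. Subtracting the equations for $M$ and
$M/2$, and using \eqref{comp}, gives the second bound in \eqref{incr}.
Finally, \eqref{data} follows from \eqref{incr}, \eqref{comp}, and
$\nabla(G_{\le M}\circ X_M)=G^{1,M}(\Id+\nabla\rho_M)$.
\end{proof}

\section{On the higher order terms}\label{SEC:4}

\subsection{Multilinear estimates}
Let $X=y+\xi$ and $\mathbf C=\cof\nabla X$. Then
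$\mathbf C=\Id+\mathbf C_1(\xi)+\mathbf C_2(\xi,\xi)$, where
\[
\mathbf C_1(\xi)_{ij}=\delta_{ij}\dv\xi-\partial_i\xi^j,\qquad
\mathbf C_2(\xi,\tilde\xi)_{ij}
=\tfrac12\epsilon_{ikl}\epsilon_{jmn}\,\partial_m\xi^k\,\partial_n\tilde\xi^l .
\]
Both matrices have divergence free rows. Consequently $J=\det\nabla X$
satisfies $D_-J=\dv(\mathbf C^TD_-\xi)$. With $F=D_+D_-\xi$, this gives
\begin{equation}\label{J}
D_+D_-J=\dv\big((D_+\mathbf C)^TD_-\xi+\mathbf C^TF\big).
\end{equation}
The system \eqref{Lag} requires that \eqref{J} vanish and that
$(\nabla X)^TF$ be a gradient. Let $\mathbb Q=\nabla\Delta^{-1}\dv$ and
$\mathbb P=\Id-\mathbb Q$. We shall solve
\begin{equation}\label{sys}
\begin{split}
\xi&=\zeta+\cD F,\\
F&=-\mathbb Q\big[(D_+\mathbf C)^TD_-\xi+(\mathbf C-\Id)^TF\big]
-\mathbb P\big[(\nabla\xi)^TF\big].
\end{split}
\end{equation}
Write $U=(\xi,F)$ and $\|U\|=\|\xi\|_{\cX}+\|F\|_{\cY}$. We call $U$ regular
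if $\xi$ is regular and $F\in\cS(w)$. Inserting $\mathbf C_1$ and
$\mathbf C_2$, we write the right side of the second equation as
$T_2(U,U)+T_3(U,U,U)$, with $T_2$ bilinear and $T_3$ trilinear.

\begin{lemma}\label{LEM:multi}
For $\ell=2,3$ and regular $V_1,\dots,V_\ell$, we have
$T_\ell(V_1,\dots,V_\ell)\in\cS(w)$ and
\[
\|T_\ell(V_1,\dots,V_\ell)\|_{\cY}\les\prod_{j=1}^\ell\|V_j\| .
\]
\end{lemma}

\begin{proof}
By \eqref{emb}, each expression in square brackets in \eqref{sys} is a sum
of products of the types
\begin{equation}\label{types}
\cZ_+\cdot\cZ_-,\qquad \cA\cdot\cZ_+\cdot\cZ_-,\qquad
\cA\cdot\cN(w),\qquad \cA\cdot\cA\cdot\cN(w).
\end{equation}
So \eqref{prod1} and Lemma \ref{LEM:CZ} bound $T_\ell$ in $\cN(w)$.
Lemma \ref{LEM:CZ} also gives the claim about $\cS(w)$.

The gradients $\nabla\mathbb QW$ and $\nabla\mathbb PW$ are obtained by
applying multipliers as in Lemma \ref{LEM:CZ} to $\dv W$ and to $\curl W$,
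respectively. We have
\begin{align*}
\dv\big[(D_+\mathbf C)^TD_-\xi\big]&=D_+\mathbf C_{ij}\,D_-\partial_j\xi^i,\\
\dv\big[(\mathbf C-\Id)^TF\big]&=(\mathbf C-\Id)_{ij}\,\partial_jF^i,\\
\curl\big[(\nabla\xi)^TF\big]&=\nabla F^i\times\nabla\xi^i .
\end{align*}
These identities hold separately for each homogeneous part, also with
distinct arguments. Their right sides are again of the types \eqref{types},
since $\cX$ controls $\nabla\xi$ and $\cY$ controls $\nabla F$.
This bounds $\nabla T_\ell$ in $\cN(w)$.
\end{proof}

\subsection{Summation of the expansion}
Given a regular $\zeta$, let $U_1=(\zeta,0)$. For $n\ge2$, define the $n$th
order term $U_n=(\xi_n,F_n)$ by $\xi_n=\cD F_n$ and
\begin{equation}\label{rec}
F_n=\sum_{n_1+n_2=n}T_2(U_{n_1},U_{n_2})
+\sum_{n_1+n_2+n_3=n}T_3(U_{n_1},U_{n_2},U_{n_3}).
\end{equation}

\begin{proposition}\label{PROP:series}
There is $\eta_0>0$, independent of $I$, with the following properties.

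\smallskip\noindent
\textup{(i)} If $\zeta,\tilde\zeta$ are regular and have $\cX$ norm at most
$\eta_0$, then $\xi[\zeta]=\sum_n\xi_n$ converges absolutely in $\cX$, and
\[
\|\xi[\zeta]\|_{\cX}\le2\|\zeta\|_{\cX},\qquad
\|\xi[\zeta]-\xi[\tilde\zeta]\|_{\cX}\le4\|\zeta-\tilde\zeta\|_{\cX}.
\]

\noindent
\textup{(ii)} Let $u_*,b_*\in\cS(\jb x^{-4})$ be real and divergence free,
and let $X_*$ solve \eqref{lines} for the field $b_*$. Suppose that
\[
\zeta=\zeta\big[(u_*+b_*)\circ X_*,\,(u_*-b_*)\circ X_*\big]
\]
satisfies $\|\zeta\|_{\cX}\le\eta_0$, and put $\xi=\xi[\zeta]$ and $X=y+\xi$.
Then $z^\pm=(D_\pm\xi)\circ X^{-1}$ defines the smooth solution of
\eqref{MHD} on $I'$ with data $(u_*,e+b_*)$.
\end{proposition}

\begin{proof}
(i) The term $U_n$ is a sum over ordered trees with $n$ leaves in which each
inner vertex has two or three children. The number of these trees grows at
most exponentially. By Lemmas \ref{LEM:lin}\,(iii) and \ref{LEM:multi},
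$U_n$ is thus the diagonal of an $n$-linear map with
\begin{equation}\label{Un}
\|U_n(\zeta_1,\dots,\zeta_n)\|\le C_2^{n-1}\prod_{j=1}^n\|\zeta_j\|_{\cX}.
\end{equation}
This proves (i) when $C_2\eta_0\le\frac12$.

\smallskip\noindent
(ii) We first show that the sum is regular on $I'$. The maps $U_n$ commute
with spatial translations. By the Leibniz rule, $\partial^\nu U_n$ is a sum
of $n^{|\nu|}$ terms, in each of which at most $|\nu|$ arguments are
differentiated. So \eqref{Un} gives $\sum_n\|\partial^\nu U_n\|<\infty$ for
every $\nu$. Lemma \ref{LEM:field} then gives
$\sum_n\|\partial^\nu D_\pm\xi_n\|_{E(w_\pm)}<\infty$ on $I'$, for every $\nu$.

Let $S_\nu=\sum_{n\le n_0}\|\partial^\nu F_n\|_{E(w)}$, computed on $I'$.
We have $\sum_n\|\nabla\xi_n\|_{E(w_0)}\le2\eta_0$. Hence \eqref{rec} and
Lemma \ref{LEM:CZ} give
\[
S_\nu\le C\eta_0S_\nu+C(\nu,\zeta,I)\Big(1+\sum_{|\nu'|<|\nu|}S_{\nu'}\Big),
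\]
where the first constant does not depend on $\nu$, $\zeta$, or $I$.
For small $\eta_0$, induction on $|\nu|$ bounds $S_\nu$ uniformly in $n_0$.
Thus $(\xi,F)=\sum_nU_n$ is regular on $I'$ and solves \eqref{sys} there.

We may assume $\|\nabla\xi\|_\infty\le\frac12$, so that each $X(t)$ is a
diffeomorphism of $\R^3$. By \eqref{lines} and the definition of $\zeta$, we
have $X(0)=X_*$ and $\partial_tX(0)=u_*\circ X_*$. Therefore $J=1$ and
$\partial_tJ=0$ at $t=0$. Taking the divergence of the second equation in
\eqref{sys} and using \eqref{J}, we find $D_+D_-J=0$. Hence $J\equiv1$.
Taking the curl, we find $\curl((\nabla X)^TF)=0$. Hence
$F=-(\nabla p)\circ X$ for some $p$.

Define $u\circ X=\partial_tX$ and $B\circ X=\partial_3X$. These fields are
divergence free, because $J\equiv1$. The identity
$\partial_t^2X-\partial_3^2X=F$ is the first equation in \eqref{MHD}, and
$\partial_t\partial_3X=\partial_3\partial_tX$ is the second.
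By \eqref{w1}, the fields $z^\pm$ and $\nabla p$ are continuous in time with
values in every $H^m$. Such a solution is unique by the usual $L^2$ energy
estimate.
\end{proof}

\section{Proof of Theorem \ref{THM:1}}\label{SEC:5}

\noindent
{\bf Step 1: the event.}
Let $u_M$ and $b_M$ be the dyadic shells of $u_0$ and $b_0$. We define $X_M$
on the whole probability space, starting from $X_{1/2}=\id$.
If \eqref{hyp} holds with $\eta=\eta_1$ for all $L\le M$, we take $X_M$ from
Proposition \ref{PROP:lines}. Otherwise we set $X_M=\id$.
Then $X_{M/2}$ depends only on the Gaussians with $|n|\le M/2$, and is
independent of $(u_M,b_M)$. Put
\[
\Lambda_u=\sum_MM^{1+2\theta}[u_M]_{X_{M/2}},\qquad
\Lambda_b=\sum_MM^{1+2\theta}[b_M]_{X_{M/2}} .
\]
We apply Lemma \ref{LEM:prob} conditionally on $X_{M/2}$ and sum over $M$.
This gives $\|\Lambda_u\|_{L^r}\les\sqrt r\,\|\phi_1\|_{\cF^s}$ and
$\|\Lambda_b\|_{L^r}\les\sqrt r\,\|\phi_2\|_{\cF^s}$ for all $r\ge2$.
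By Chebyshev's inequality,
\begin{equation}\label{tail}
P(\Lambda_u>\lambda)\le C\exp\Big(-\frac{c\lambda^2}{\|\phi_1\|_{\cF^s}^2}\Big),
\qquad
P(\Lambda_b>\lambda)\le C\exp\Big(-\frac{c\lambda^2}{\|\phi_2\|_{\cF^s}^2}\Big).
\end{equation}
Let $\Sigma=\{\Lambda_u+\Lambda_b\le\eta_2\}$ for a small constant
$\eta_2\le\eta_1$. After undoing the normalization of $\bar B$, \eqref{tail}
gives the stated probability.

\smallskip\noindent
{\bf Step 2: convergence.}
On $\Sigma$, Proposition \ref{PROP:lines} applies for every $M$. Let
\[
\zeta^N=\zeta\big[(u_{\le N}+b_{\le N})\circ X_N,\,
(u_{\le N}-b_{\le N})\circ X_N\big].
\]
By \eqref{data} and Lemma \ref{LEM:lin}\,(ii),
\[
\|\zeta^N\|_{\cX_\R}\les\eta_2,\qquad
\|\zeta^N-\zeta^{N/2}\|_{\cX_\R}\les\eta_2N^{-\theta}.
\]
For small $\eta_2$, Proposition \ref{PROP:series} shows that $(u^N,b^N)$ is
global, and that $\xi^N=\xi[\zeta^N]$ converges in $\cX_\R$ to some $\xi$.

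Lemma \ref{LEM:field} applies to the partial sums of the expansions, and
hence to the $\xi^N$ and their differences. So $D_\pm\xi^N$ converges
uniformly relative to $w_\pm$, with uniform weighted $C^\beta$ bounds.
The maps $y+\xi^N(t,y)$ are uniformly bi-Lipschitz and stay at bounded
distance from the identity. They converge uniformly, and so do their
inverses. It follows that
\[
|z^{\pm,N}-z^{\pm,N'}|\les\|\xi^N-\xi^{N'}\|_{\cX}^\beta\,w_\pm,\qquad
\sup_{N,t}\|z^{\pm,N}(t)\|_{C^\beta}<\infty .
\]
By \eqref{w1} and interpolation, $z^{\pm,N}$ converges in $L^2\cap C^\alpha$,
uniformly in time. The weak formulation of \eqref{MHD} and the conservation
of $\|z^\pm\|_{L^2}$ pass to the limit.

With $X=y+\xi$, the map $(t,y)\mapsto(t,X(t,y))$ is a $C^1$ diffeomorphism,
and $\partial_tX=u\circ X$. By the chain rule, the label $y$ is constant along
any trajectory of $u$. So $X(t)\circ X(0)^{-1}$ is the only flow of $u$.
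This proves (i) and (iii).

\smallskip\noindent
{\bf Step 3: other cutoffs.}
For small $\delta$, choose dyadic $N<M$, both comparable to $\delta^{-1}$,
such that $\chi(\delta k)=1$ for $|k|\le3N$ and $\chi(\delta k)=0$ for
$|k|\ge M/4$. Then
\[
\chi(\delta D)b_0=b_{\le N}+\tilde b,\qquad
\tilde b=\chi(\delta D)\sum_{N<L\le M}b_L\in\cB_M .
\]
By \eqref{incr}, $L\|X_{L/2}-X_N\|_{\bA}\les_\chi1$ for these $L$.
So \eqref{e1} and \eqref{e2} give
$[\tilde b]_{X_N}\les_\chi\Lambda_bN^{-1-2\theta}$, which is at most
$\Lambda_bM^{-1-\theta}$ for small $\delta$. The same holds for $u_0$ with
$\Lambda_u$. We may therefore apply Proposition \ref{PROP:lines} to the
sequence $b_1,\dots,b_N,0,\dots,0,\tilde b$, and to its analogue for $u$.
The resulting linear solution is within $O(\eta_2M^{-\theta})$ of $\zeta^N$
in $\cX$. The argument of Step 2 now proves (ii).

\smallskip\noindent
{\bf Step 4: scattering.}
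We treat $z^+$ as $t\to\infty$; the other cases are symmetric. Set
\[
Z_t(y)=D_+\xi(t,y-te),\qquad \Theta_t(y)=y+\xi(t,y-te).
\]
Then $z^+(t,\cdot-te)=Z_t\circ\Theta_t^{-1}$. We pass to the limit in the last
bound of Lemma \ref{LEM:field}, and use the definition of $\cX$.
For $0<h\le1$, this gives
\[
|Z_{t+h}(y)-Z_t(y)|+|\Theta_{t+h}(y)-\Theta_t(y)|\les\jb{y-2te}^{-\frac43}.
\]
The right side is summable over unit steps in $t$, so $Z_t$ and $\Theta_t$
converge locally uniformly. The maps $\Theta_t$ are uniformly bi-Lipschitz
and at bounded distance from the identity. Hence $Z_t\circ\Theta_t^{-1}$
also converges locally uniformly. It is dominated by
$C\jb x^{-4/3}\jb{x'}^{-1/3}$, which belongs to $L^2$ and vanishes at
infinity. This proves (iv). \qed

\section{Proof of Theorem \ref{THM:2}}\label{SEC:6}

Let $\Sigma'=\{\Lambda_b\le\eta_2,\ \Lambda_u<\infty\}$. Its probability is
bounded as claimed by \eqref{tail}. If $\phi_2=0$, then $\Lambda_b=0$ and
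$P(\Sigma')=1$.

On $\Sigma'$, Proposition \ref{PROP:lines} applies for every $M$.
By \eqref{data}, the sequences $a_u^N=u_{\le N}\circ X_N$ and
$a_b^N=b_{\le N}\circ X_N$ are Cauchy in $\bD$, with norms $O(\Lambda_u)$ and
$O(\Lambda_b)$. Since
$\zeta^N=\zeta[a_u^N,a_u^N]+\zeta[a_b^N,-a_b^N]$, Lemma \ref{LEM:lin}\,(ii) gives
\[
\|\zeta^N\|_{\cX_{[-T,T]}}\les T^{\gamma-\beta}\Lambda_u+\Lambda_b .
\]
The same bound holds for the cutoffs of Step 3 above. For small $\eta_2$,
and for $T$ small in terms of $\Lambda_u$, the norm is at most $\eta_0$.
The constant $\eta_0$ in Proposition \ref{PROP:series} does not depend on $T$.
Steps 2 and 3 of Section \ref{SEC:5} therefore apply with $I=[-T,T]$, and give
the theorem on $[-\frac T2,\frac T2]$. \qed

\appendix

\section{On the divergence of the first order term}\label{APP}

The expansion \eqref{rec} is in powers of $\nabla\zeta$ and its derivatives.
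We show that for $s\le\frac12$ the variance of $\nabla\zeta$ is unbounded.

\begin{lemma}
Let $0<s\le\frac12$, $\bar B=e$, and $\phi_2=0$, and let $\phi_1$ be given by
\eqref{example}. For every $t\ne0$, we have
$\mathbb E\|\nabla\zeta^N(t)\|_{L^2}^2\to\infty$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Here $X_N=\id$ and
$\zeta^N=\frac12\int_{-t}^tu_{\le N}(y+\sigma e)\,d\sigma$.
By Plancherel's theorem,
\[
\mathbb E\|\nabla\zeta^N(t)\|_{L^2}^2
\sim\sum_{|n|\le N}\int\psi(k-n)^2\,
\frac{|k|^2|k'|^2}{\jb k^{2s+5}}\,\frac{\sin^2(tk_3)}{k_3^2}\,dk .
\]
We have $\sum_n\psi(k-n)^2\gtrsim1$. Restricting to
$|k_3|\le\min(1,|t|^{-1})$, we obtain the lower bound
$c(t)\int_1^{N-3}r^{-2s}\,dr$, which diverges for $s\le\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} H. Abidi, P. Zhang, \emph{On the global solution of a 3-D MHD
system with initial data near equilibrium}, Comm. Pure Appl. Math. 70 (2017).

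\bibitem{BSS} C. Bardos, C. Sulem, P.-L. Sulem, \emph{Longtime dynamics of a
conductive fluid in the presence of a strong magnetic field},
Trans. Amer. Math. Soc. 305 (1988).

\bibitem{BBV} R. Beekie, T. Buckmaster, V. Vicol, \emph{Weak solutions of
ideal MHD which do not conserve magnetic helicity}, Ann. PDE 6 (2020).

\bibitem{BOP1} \'A. B\'enyi, T. Oh, O. Pocovnicu, \emph{Wiener randomization on
unbounded domains and an application to almost sure well-posedness of NLS},
Excursions in Harmonic Analysis, Vol. 4, Birkh\"auser, 2015.

\bibitem{BOP} \'A. B\'enyi, T. Oh, O. Pocovnicu, \emph{Higher order expansions
for the probabilistic local Cauchy theory of the cubic nonlinear
Schr\"odinger equation on $\R^3$}, Trans. Amer. Math. Soc. Ser. B 6 (2019).

\bibitem{Bo} J. Bourgain, \emph{Invariant measures for the 2D-defocusing
nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).

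\bibitem{BL} J. Bourgain, D. Li, \emph{Strong ill-posedness of the
incompressible Euler equation in borderline Sobolev spaces},
Invent. Math. 201 (2015).

\bibitem{Br} B. Bringmann, \emph{Almost sure local well-posedness for a
derivative nonlinear wave equation}, arXiv:1809.00220.

\bibitem{BLS} B. Bringmann, J. L\"uhrmann, G. Staffilani, \emph{The wave maps
equation and Brownian paths}, Comm. Math. Phys. 405 (2024).

\bibitem{BT} N. Burq, N. Tzvetkov, \emph{Random data Cauchy theory for
supercritical wave equations I: local theory}, Invent. Math. 173 (2008).

\bibitem{CL} Y. Cai, Z. Lei, \emph{Global well-posedness of the incompressible
magnetohydrodynamics}, Arch. Ration. Mech. Anal. 228 (2018).

\bibitem{CG} R. Catellier, M. Gubinelli, \emph{Averaging along irregular
curves and regularisation of ODEs}, Stochastic Process. Appl. 126 (2016).

\bibitem{CHR} M. Colombo, E. Hess-Childs, K. Rowan, \emph{Effective Lagrangian
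regularity and the uniqueness threshold for random H\"older velocity fields},
arXiv:2608.05931.

\bibitem{DNY} Y. Deng, A. Nahmod, H. Yue, \emph{Invariant Gibbs measures and
global strong solutions for nonlinear Schr\"odinger equations in dimension
two}, Ann. of Math. 200 (2024).

\bibitem{FLS} D. Faraco, S. Lindberg, L. Sz\'ekelyhidi, \emph{Bounded solutions
of ideal MHD with compact support in space-time},
Arch. Ration. Mech. Anal. 239 (2021).

\bibitem{HXY} L.-B. He, L. Xu, P. Yu, \emph{On global dynamics of three
dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves},
Ann. PDE 4 (2018).

\bibitem{KT} M. Keel, T. Tao, \emph{Local and global well-posedness of wave
maps on $\R^{1+1}$ for rough data}, Int. Math. Res. Not. (1998).

\bibitem{LM} J. L\"uhrmann, D. Mendelson, \emph{Random data Cauchy theory for
nonlinear wave equations of power-type on $\R^3$},
Comm. Partial Differential Equations 39 (2014).

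\bibitem{Sch} P. G. Schmidt, \emph{On a magnetohydrodynamic problem of Euler
type}, J. Differential Equations 74 (1988).

\bibitem{WZ} D. Wei, Z. Zhang, \emph{Global well-posedness of the MHD equations
in a homogeneous magnetic field}, Anal. PDE 10 (2017).

\bibitem{Y} L. C. Young, \emph{An inequality of the H\"older type, connected
with Stieltjes integration}, Acta Math. 67 (1936).

\bibitem{Z} H. Zhang, preprint on low regularity local well-posedness for ideal
incompressible MHD with a constant initial magnetic field.

\bibitem{ZF} T. Zhang, D. Fang, \emph{Random data Cauchy theory for the
generalized incompressible Navier--Stokes equations},
J. Math. Fluid Mech. 14 (2012).

\end{thebibliography}

\end{document}
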